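\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pre}{\mathbb{P}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\mar}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{An invariance principle for the planar Poisson Lorentz gas\\
up to the percolation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A point particle is reflected by unit discs centred at the points of a planar Poisson process.
We prove that, at every density at which the discs leave an unbounded vacant region, the motion
in that region converges under diffusive scaling to a Brownian motion with finite and positive
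variance. The density is fixed and need not be small. The convergence holds in probability with
respect to the frozen environment, and hence also in the annealed sense. In almost every
environment the billiard in the unbounded region is recurrent and ergodic.
\end{abstract}

\section{Introduction}

\subsection{A chaotic dynamical system}

Put a disc $D(a)$ of radius one at each point $a$ of a locally finite set $\omega\subset\R^2$,
the \emph{environment}. The discs may overlap. A particle $X_t$ moves between them at unit speed
and is reflected specularly. We let $\omega$ be a Poisson process of intensity $\rho>0$, with law
$\pre$ and expectation $\Ee$. This is the random Lorentz gas.

The vacant set has a critical intensity $\rho_c\in(0,\infty)$ \cite{MR,ATT}. For $\rho\ge\rho_c$
all of its components are almost surely bounded, so the particle is trapped. For $\rho<\rho_c$
there is exactly one unbounded component $V^\infty_\omega$, and the probability of a vacant
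crossing of a rectangle of fixed shape tends to one as the rectangle grows.

\subsection{Random initial data}

Once $\omega$ is frozen, only the initial position and velocity are random. The basic question
is whether $X^T_t=T^{-1/2}X_{Tt}$ converges to a nondegenerate Brownian motion when
$\rho<\rho_c$. Lutsko and T\'oth \cite{LT} call this problem, in either its quenched or its
annealed form, the Holy Grail of the subject.

The particle meets the same discs again and again, so the environment supplies little fresh
randomness. The hyperbolicity is also far from uniform. Free flights are unbounded, gaps are
arbitrarily narrow, and the corners formed by overlapping discs can cut unstable curves faster
than the dynamics stretches them.

\subsection{Summary of main results}

We prove the invariance principle for every $\rho<\rho_c$ (Theorem~\ref{thm:IP}), together with
recurrence and ergodicity (Theorem~\ref{thm:Rec}). The billiard is first represented exactly as a
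Markov chain on a countable set (Theorem~\ref{thm:MC}), and the chain is shown to be locally well
connected (Theorem~\ref{thm:Link}). These two steps apply to any frozen environment obeying mild
growth conditions.

The remaining difficulty is to show that the particle cannot travel far using only exceptional
states of the chain. We do this without a growth lemma, by inserting four discs into the
environment. Section~\ref{sec:Outline} outlines the argument.

\subsection{Related work}

Our starting point is the paper of Leskel\"a and Stenlund \cite{LS}, who proved limit theorems
for a unidirectional chaotic walk in a frozen environment, with the random Lorentz gas as a
motivation. We follow their plan: represent the dynamics as a random walk, treat regular frozen
environments, and only then bring in the law of the environment. For further deterministic walks
see Aimino and Liverani \cite{AL}.

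The periodic gas with finite horizon is diffusive by Bunimovich and Sinai \cite{BS}. For
aperiodic gases with finite horizon, Lenci \cite{Lenci} showed that recurrence implies
ergodicity; see \cite{CL,DL} for recent developments. Finite tables with corners are treated by
De Simoi and T\'oth \cite{DST}.

The limit theorems for Poisson scatterers that we know from the literature all let the density
tend to zero. The Boltzmann--Grad limit is due to Gallavotti, Spohn, and Boldrighini, Bunimovich
and Sinai \cite{Gal,Spohn,BBS}. Closest to our result is the invariance principle of Lutsko and
T\'oth \cite{LT}, refined in \cite{Toth25,MW}. It holds in three dimensions, in a joint limit in
which time grows at most like a power of the inverse density.

Several tools below are borrowed. The monotone form in Lemma~\ref{lem:Window} is a nonlinear
version of Wojtkowski's \cite{Woj}, and our use of convexity is in the spirit of Burago, Ferleger
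and Kononenko \cite{BFK}. Random windows go back to Kalikow \cite{Kal} and Comets, Fern\'andez and
Ferrari \cite{CFF}; a different countable Markov coding of billiards is given in \cite{LM}.
Sections~\ref{sec:Leaves}--\ref{sec:Link} adapt the local ergodic theorem of Sinai and Chernov
\cite{SC,LW}. The last step is the martingale method under a sector condition \cite{KV,Var,KLO},
with time reversal used much as in T\'oth's work on persistent walks \cite{Toth86}.

\subsection{Organization of the paper}

The results are stated in Section~\ref{sec:Main}. Section~\ref{sec:Frozen} deals with frozen
environments and Section~\ref{sec:Poisson} with Poisson ones. Section~\ref{sec:Concl} lists what
remains open, and the appendix contains a percolation estimate. Constants $c,C$ may change from
line to line.

\section{Main results}\label{sec:Main}

\subsection{Representation as a random walk}

Call an open ball \emph{$\ell$-regular} if
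\begin{itemize}
\item[(R1)] it contains at most $\ell^3$ centres;
\item[(R2)] the distance between any two of them differs from $0$ and from $2$ by at least
$\exp(-\ell^{1/10})$;
\item[(R3)] every closed $1\times\ell^{1/10}$ rectangle in it contains a centre.
\end{itemize}
The environment is \emph{$M$-regular at $z$} if $B(z,10\ell)$ is $\ell$-regular for every integer
$\ell\ge M$. It is \emph{regular} if this holds for some $M$ and $z$. We always take $M$ large.
For fixed $C$, a ball of radius $C\ell$ fails to be $\ell$-regular with probability
$O(e^{-c\ell^{1/10}})$, so Poisson environments are almost surely regular.

Let $V_\omega$ be the union of the vacant components of diameter at least one. All trajectories
are taken in $V_\omega$. Collision $k$ takes place at $q_k\in\partial D(a_k)$, where the outer
normal is $n_k$. Flight $k$ is the segment $[q_k,q_{k+1}]$, with length $\tau_k$ and direction
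$v_k$. Thus $v_k-v_{k-1}=2c_kn_k$, where $c_k=\cos\varphi_k$ and $\varphi_k$ is the angle of
reflection. The measure $\mu=c_0\,dq_0\,d\varphi_0$ is invariant under the collision map and
under time reversal, and almost every trajectory avoids tangencies and corners \cite{CM}. We
regard $\mu$ as a measure on collisions, flights or trajectories. Attaching independent uniform
variables $U_k\in[0,1]$ to the flights gives a measure $\hat\mu$.

A \emph{state} is a finite word $w=(a_i,\dots,a_0,\dots,a_j)$ of centres with a distinguished
letter $a_0$, its \emph{location}. The reversed word is denoted by $\bar w$.

\begin{thm}\label{thm:MC}
Let $\omega$ be regular and let $L$ be a large integer. The states $Z_k$ constructed in
Section~\ref{sec:MC} with base level $L$ are located at $a_k$ and form a stationary Markov chain
under $\hat\mu$. The weights
\[
 \kappa(w)=\hat\mu(Z_0=w)\le4\pi,\qquad \kappa(w,w')=\hat\mu(Z_0=w,\,Z_1=w')
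\]
satisfy $\kappa(w,w')=\kappa(\bar w',\bar w)$. The construction commutes with translations, and
$(Z_k)$ determines the trajectory almost everywhere.
\end{thm}

\subsection{Connectivity in regular frozen environments}

If $B(z,2\eta)\subset V_\omega$, the \emph{chart} $\cA(z,\eta)$ is the set of trajectories whose
flight $0$ meets $B(z,\eta)$. Two states are \emph{$K$-linked} if they are joined by a sequence
of at most $K$ states, located within distance $K$ of one another, in which consecutive states
satisfy $\kappa(w,w')+\kappa(w',w)\ge1/K$.

\begin{thm}\label{thm:Link}
Given $L,M,\eta,\eps$, there is $K$ with the following property. If $\omega$ is $M$-regular at a
point within distance $M$ of $z$, and $\cA(z,\eta)$ is a chart, then some set of pairwise
$K$-linked states contains $Z_0$ and $Z_1$ on all of $\cA(z,\eta)$ except a subset of
$\hat\mu$-measure $\eps$.
\end{thm}

\subsection{Limit theorems for Poisson environments}

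Let $W$ be a standard planar Brownian motion.

\begin{thm}[Invariance principle]\label{thm:IP}
For every $\rho\in(0,\rho_c)$ there is a constant $\sigma\in(0,\infty)$ such that
\[
 \lim_{T\to\infty}\Ee\left|\int_{V^\infty_\omega\times S^1}
 \bigl(F(X^T)-EF(\sigma W)\bigr)\,g(x,v)\,dx\,dv\right|=0
\]
for every integrable $g$ on $\R^2\times S^1$ and every bounded continuous $F$ on
$C([0,\infty),\R^2)$. Here $(x,v)$ is the initial condition.
\end{thm}

By translation invariance this includes the annealed statement. If the particle starts at the
origin in a uniform direction and $\omega$ is conditioned on $0\in V_\omega^\infty$, then $X^T$
converges in law to $\sigma W$.

\begin{thm}[Recurrence and ergodicity]\label{thm:Rec}
For $\rho\in(0,\rho_c)$ and almost every $\omega$, the collision map in $V^\infty_\omega$ is
conservative and ergodic.
\end{thm}

\section{Proofs for regular nonrandom environments}\label{sec:Frozen}

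\subsection{Collisions and margins}

Let $e_k$ be the distance from $q_k$ to the discs other than $D(a_k)$. Let $d_k$ be the distance
from flight $k$ to those discs, other than its two end discs, whose centres project
orthogonally onto it. The \emph{margin} of flight $k$ is
\[
 \mar_k=\min\{d_k,\ c_k^2,\ c_{k+1}^2,\ c_ke_k,\ c_{k+1}e_{k+1}\}.
\]
It is a lower bound for $\tau_k$ and for the distance from the flight to any third disc. If the
line of the flight moves by $s\mar_k$, then $c_k^2$ changes by $O(sc_k^2)$ and $q_k$ moves by
$O(s\mar_k/c_k)=O(se_k)$, and likewise at the other end. This gives the following fact.
\begin{itemize}
\item[(P)] Suppose that the line moves by at most $s\mar_k$ within distance one of the flight,
with $s$ below an absolute constant. Then it still carries a flight between the same discs, of
margin at least $\mar_k/2$, and $\log\tau_k$, $\log c_k$, $\log c_{k+1}$ change by $O(s)$.
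\end{itemize}

\begin{lem}\label{lem:Basic}
Inside an $\ell$-regular ball, at distance at least $3$ from its boundary, flights have length at
most $\ell^{1/10}$, a trajectory makes at most $e^{C\ell^{1/10}}$ collisions per unit time, and
the flights of margin less than $\eps$ have measure at most $e^{C\ell^{1/10}}\eps$.
\end{lem}
\begin{proof}
The first claim follows from (R3). Put $\zeta=\exp(-\ell^{1/10})$ and consider the circles that
come within $\zeta^3$ of a point $x$ of the trajectory. By (R2), no two of their normals near $x$
are within angle $\zeta/2$ of being parallel or antiparallel. If the normals lay in no
half-plane, every direction would have scalar product below $-c\zeta$ with one of them. The discs
would then cover a circle of radius $C\zeta^2$ about $x$, which is impossible in $V_\omega$. Hence
some unit vector $e$ has $n\cdot e\ge c\zeta$ for all these normals, and collision $k$ increases
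$v\cdot e$ by at least $c\zeta c_k$. Of two consecutive collisions one has $c_k\ge\zeta/10$,
since otherwise both normals would be almost orthogonal to the flight between them. So there are
at most $C\zeta^{-2}$ collisions in time $\zeta^3$.

The lines within $\eps$ of being tangent to a given circle have measure $O(\eps)$. By (R2), the
points of one circle at distance in $(0,s)$ from another disc have length at most $Cs/\zeta$. Take
$s=\eps/\cos\varphi$, integrate against $\cos\varphi\,d\varphi$, and sum over pairs of discs using
(R1).
\end{proof}

Suppose that $\omega$ is $M$-regular at $z$ and $n\ge M$. The lemma and the invariance of $\mu$
give
\begin{equation}\label{eq:Margin}
 \mu\bigl(|q_0-z|\le3n,\ \text{some flight during $[-5n,5n]$ has margin}<\eps\bigr)
 \le e^{Cn^{1/10}}\eps .
\end{equation}

\subsection{Windows}

An \emph{arc} is a piece $q_0,\dots,q_N$ of a trajectory without tangencies or corners. Consider
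the pencil of rays issuing from $q_0$. Its curvature after collision $k$ satisfies \cite{CM}
\begin{equation}\label{eq:Mirror}
 B_0=\infty,\qquad B_{k+1}=2/c_{k+1}+1/(\tau_k+1/B_k).
\end{equation}
Put $g_0=1/\tau_0$ and $g_k=1/(1+\tau_kB_k)$. A pencil of opening $d\varphi_0$ arrives with width
$d\varphi_0/\prod g_k=c_N\,dq_N$, so the density of $\mu$ in the coordinates $(q_0,q_N)$ is
$c_0c_N\prod g_k$. The same holds with the factors $\bar g_k$ of the reversed arc. Hence
\begin{equation}\label{eq:Density}
 d\mu=\prod_{k=0}^{N-1}J_k\,dq_0\,dq_N,\qquad J_k=(g_k\bar g_k)^{1/2},
\end{equation}
where $c_0$ and $c_N$ are absorbed into the first and last factors.

A \emph{string} for a word $(a_i,\dots,a_j)$ is a polygonal line with vertices $y_k\in D(a_k)$
that has minimal length given its endpoints. This is a convex problem. Its solutions are
characterized by the existence of vectors $u_k$ with $|u_k|\le1$ and
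$y_{k+1}-y_k=|y_{k+1}-y_k|\,u_k$, such that $u_k-u_{k-1}$ lies in the outer normal cone of
$D(a_k)$ at $y_k$ for $i<k<j$. In particular arcs are strings. Write $|a_i\dots a_j|$ for the
least length of a string with free endpoints. This quantity is superadditive, and it is within
$4$ of the length of every string for the word.

The \emph{level-$n$ window of flight $k$} is the shortest word $(a_i,\dots,a_j)$ with
$|a_i\dots a_k|\ge n$ and $|a_{k+1}\dots a_j|\ge n$. For the window of \emph{collision} $k$ we
measure both lengths from $a_k$. In a finite arc, a window that reaches an end stops there and
also records the endpoint; we say that it is \emph{pinned} at that end.

A window \emph{certifies} flight $k$ if segment $k$ of every string for the window, respecting
the pins, has positive length, meets no third disc, and makes a turn at both of its ends. At a
pinned end we ask instead that it leave the disc transversally. For a certifying window let
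$F_k^{(n)}$ be the infimum of $J_k$ over the arcs in which this window occurs. Put $F^{(n)}_k=0$ if
the window does not certify or there is no such arc. Thus $F_k^{(n)}$ is a function of the window
and of $\omega$. It is invariant under reversal, and along any trajectory it increases with $n$.

\begin{lem}\label{lem:Window}
Let $n$ exceed an absolute constant and let $B(a_k,3n)$ be $2n$-regular. Suppose that the
level-$n$ window of flight $k$ is realized by an arc with all margins at least $e^{-2n^{1/4}}$.
Then segment $k$ of every string for the window is within $e^{-cn^{9/10}}$ of flight $k$ of this
arc, and $F_k^{(n)}\ge(1-e^{-\sqrt n})J_k$ for every arc in which the window occurs.
\end{lem}
\begin{proof}
Compare the given arc with a string $(y_i)$ whose segments have lengths $\tau_i'$. Put
\[
 \xi_i=y_i-q_i,\quad h_i=1-u_i\cdot v_i,\quad
 Q_i^-=\xi_i\cdot(u_{i-1}-v_{i-1}),\quad Q_i^+=\xi_i\cdot(u_i-v_i).
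\]
We have $|u_i-v_i|^2\le2h_i$, and $-2n_i\cdot\xi_i\ge|\xi_i|^2$ because $y_i\in D(a_i)$. Therefore
\begin{equation}\label{eq:Q}
 Q_i^+-Q_i^-\ge c_i|\xi_i|^2,\qquad Q_{i+1}^--Q_i^+=(\tau_i+\tau_i')h_i .
\end{equation}
So $Q$ increases along the word. Also $|Q|\le4$, and $Q=0$ at a pinned end.

Let $T=(2n)^{1/10}$. Take a block of flights of duration in $[4T,5T]$, over which $Q$ increases
by $\Delta$. Some flight $i$ among those covering the first $T$ units of time has
$h_i\le\Delta/T$. The later collisions inside the block have $\sum c_j\ge1/(100T)$. Otherwise the
path would stay within $1/10$ of a straight segment of length $2T$, contradicting (R3). Stop this
sum when it first reaches $1/(100T)$. One of its terms has $|\xi_j|^2\le100T\Delta$.

The cross product $\xi\wedge v$ changes by at most $\tau'\sqrt{2h}$ along a flight and by at most
$2c|\xi|$ at a collision. By \eqref{eq:Q} and the Cauchy--Schwarz inequality, its total change
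between $i$ and $j$ is at most $C\sqrt{T\Delta}$. Hence
\[
 |Q_i^+|\le|\xi_i\wedge v_i|\sqrt{2h_i}+2h_i\le C\Delta .
\]
It follows that a positive $Q$ grows by a factor $1+1/C$ per block to the right, and a negative
$Q$ does so to the left. Thus $|Q|\le e^{-cn^{9/10}}$ within time $2n/3$ of flight $k$. By
\eqref{eq:Q}, $|\xi_i|$ and $|u_i-v_i|$ obey a bound of the same form within time $n/2$. This is
far below the margins, so the window certifies.

If the string is itself an arc, then over this range its $\tau_i$ and $c_i$ are
$e^{-cn^{9/10}}$-close to the given ones. Since $B_i\ge2$, step $i$ of \eqref{eq:Mirror} contracts
differences by $(1+2\tau_i)^{-2}$, and over time $n/3$ these factors multiply to
$e^{-cn^{9/10}}$. There are at most $e^{Cn^{1/10}}$ steps. So the two values of $\log g_k$ differ
by $e^{-cn^{9/10}}$, and the same holds for $\log\bar g_k$.
\end{proof}

By \eqref{eq:Q}, an arc is the only string with its word and endpoints. So \eqref{eq:Density} is
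a global formula on each word, and in a finite arc $F_k^{(n)}=J_k$ for large $n$.

\subsection{Proof of Theorem~\ref{thm:MC}}\label{sec:MC}

On an infinite trajectory put $J_k=\lim_nF_k^{(n)}$. On both finite and infinite trajectories,
give flight $k$ the \emph{mark}
\[
 \lambda_k=\min\{n\ge L:\ F_k^{(n)}\ge U_kJ_k\}
\]
and assign to it its window of level $\lambda_k$. Define $Z_0=(a_i,\dots,a_j)$, where $i$ is the
leftmost index in the windows assigned to flights $k\ge0$, and $j$ is the rightmost index in those
assigned to flights $k<0$. Define $Z_k$ by shifting.

By \eqref{eq:Margin} and the Borel--Cantelli lemma, almost every trajectory has margins at least
$e^{-s^{1/4}}$ during $[-s,s]$ for all large $s$. Lemma~\ref{lem:Window} then shows that the word
$(a_k)$ determines the trajectory. It also shows that a flight at a large time $\pm s$ has mark
above $s/2$ with probability at most $e^{-c\sqrt s}$. This bound is summable over flights, and it
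holds as well in each truncated arc $q_{-N},\dots,q_N$. Moreover, for fixed $k$ the factor $J_k$
of the truncated arc converges to that of the trajectory. Hence $Z_0$ is finite, and the states
computed in the truncated arc converge in measure to the true ones.

By \eqref{eq:Density}, the word, endpoints and marks of the truncated arc have joint density
\begin{equation}\label{eq:Product}
 1\{q_{-N}\in V_\omega\}\prod_{k=-N}^{N-1}\bigl(F_k^{(\lambda_k)}-F_k^{(\lambda_k-1)}\bigr),
\end{equation}
where $F^{(L-1)}$ is read as $0$. This formula is valid for \emph{all} words and endpoints,
whether or not they come from an arc. Indeed, if no factor vanishes, then every flight is
certified by some window. The string with these endpoints is then an arc.

Fix $w$ and let $N$ be large. The event $Z_0=w$ fixes the letters of $w$ and imposes one
condition on the flights $k<0$ and another on the flights $k\ge0$. The first condition and the
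factors with $k<0$ involve only $w$ and the data at negative indices, and symmetrically for
$k\ge0$. So given $Z_0=w$ the two halves of the data are independent. The states $Z_k$ with $k>0$
are functions of $w$ and the right half, and those with $k<0$ of $w$ and the left half. Letting
$N\to\infty$ gives the Markov property. Stationarity and the symmetry of $\kappa$ follow from
those of $\mu$ and $F$. \qed

\subsection{Stable curves}\label{sec:Leaves}

Fix $M,\eta$ and put $z=0$. Let $\cK$ be the set of environments allowed in
Theorem~\ref{thm:Link}. It is compact under local convergence. On $\cA=\cA(0,\eta)$ use the
direction $\alpha$ of the flight and its signed distance $p$ from $0$ as coordinates, so that
$\mu=d\alpha\,dp$. Curves may extend to $|p|\le3\eta/2$. Call a curve \emph{increasing} if
$dp/d\alpha\in[\eta,M]$ and \emph{decreasing} if $-dp/d\alpha\in[\eta,M]$. The slope of a pencil
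is the signed distance back to its focus.

The \emph{forward leaf} of order $N$ through $x\in\cA$ is the curve on which $a_1,\dots,a_N$ and
$q_N$ are constant. It is a converging pencil, and by \eqref{eq:Mirror} it is decreasing. Backward
leaves are defined by time reversal and are increasing.

\begin{lem}\label{lem:Leaves}
Let $\omega_0\in\cK$, $K\ge1$ and $\eps>0$. There is a finite union $S^+$ of semialgebraic
decreasing curves such that, for each small $\delta$, the following holds with some $C_\delta$ for
all $\omega\in\cK$ near $\omega_0$. Outside a set $E^+$ of measure $\eps\delta$, the forward leaf
of any order $N$ through $x$ extends in both directions to distance
\[
 \min\{K\delta,\ \dist(x,S^+)-\delta\}
\]
from $x$. On this piece $|\nabla q_N|$ varies by a factor at most $C_\delta$, and the margins of
flights $1,\dots,N-1$ are at least $1/C_\delta$ times those of $x$.
\end{lem}
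\begin{proof}
Let $E^+$ consist of the $x$ for which a flight starting at some time $s\ge t$ has margin below
$\delta e^{-\sqrt s}$. By \eqref{eq:Margin}, $\mu(E^+)\le\eps\delta$ for a large $t$ that does not
depend on $\delta$.

Let $S^+$ be the closure of the set of lines whose forward trajectory in $\omega_0$ meets a
tangency or a corner before time $2t$. Only finitely many words are involved, by
Lemma~\ref{lem:Basic}. The tangents to a circle and the lines through a corner form pencils that
converge to the singular point, so $S^+$ has the stated form. At distance at least $\delta$ from
$S^+$, the flights $k\ge1$ that start before time $t+5$ have margins bounded below, by
compactness. This persists for $\omega$ near $\omega_0$.

Move $x\notin E^+$ along its leaf by at most the stated distance. Read backwards, the pencil
widens by a factor at least $1+2\tau_k$ on flight $k$, and its opening angle never decreases.
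Hence its width and opening at time $s$ are at most $CK\delta e^{-cs^{9/10}}$. The ratios of these
displacements to the margins, summed over the flights that start after time $t$, are small if $t$
is large. By (P), the leaf continues, the margins are at worst halved, and the changes in all
$\log\tau_k$ and $\log c_k$ have a bounded sum.

Finally, $|\nabla q_N|$ is comparable to $|\partial_\alpha q_N|$. By \eqref{eq:Mirror} the latter
is a polynomial with nonnegative coefficients, of degree at most one in each $\tau_k$ and each
$1/c_k$, where $\tau_0$ is measured from the chart. So its logarithm changes by a bounded amount.
\end{proof}

Define $S^-$ and $E^-$ by time reversal. From now on ``leaf'' means the piece supplied by the
lemma. Neighbouring leaves are at distance $dq_N/|\nabla q_N|$, so the coarea formula gives two
estimates with constants independent of $N$.
\begin{itemize}
\item[(H1)] If an increasing curve meets the forward leaves of all points of $A$, then the
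intersection points have length at least $c_\delta\mu(A)$.
\item[(H2)] If all forward leaves of $A$ meet all backward leaves of $A'$, then the intersection
points have measure at least $c_\delta\mu(A)\mu(A')$.
\end{itemize}
The second follows by applying the first on each backward leaf.

\begin{lem}\label{lem:Fan}
There is $c_1=c_1(M,\eta)>0$ such that, for every $\omega\in\cK$ and every increasing curve
$\gamma\subset\cA$ of length at least $\eta$, some set $A\subset\cA$ with $\mu(A)\ge c_1$ has the
following property. For each $A'\subset A$ and each $N$, a subset of $\gamma$ of length at least
$c_1\mu(A')$ consists of points that share $a_1,\dots,a_N$ with a point of $A'$, and whose flights
$1,\dots,N-1$ have margins at least $c_1$ times those of that point.
\end{lem}
\begin{proof}
Choose $K$ so that an increasing and a decreasing curve that come within $\delta$ of each other
meet within distance $K\delta$. Let $A$ be the $\delta$-neighbourhood of the middle half of
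$\gamma$, with $E^+$ and the $2K\delta$-neighbourhood of $S^+$ removed. Each curve of $S^+$ is
transversal to $\gamma$, so $\mu(A)\ge c\eta\delta-\eps\delta-O(\delta^2)$. Take $\eps$ small, then
$\delta$ small, and use (H1). Finitely many neighbourhoods cover $\cK$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Link}}\label{sec:Link}

By compactness it suffices to work near one $\omega_0\in\cK$. Fix $K_0$ large in terms of $M$ and
$\eta$. Apply Lemma~\ref{lem:Leaves} in both time directions, with $K_0^2$ and with
$\eps_1\ll\eps/K_0^2$. Then fix $\delta$ small. Below, $o(1)$ denotes a quantity that can be made
arbitrarily small \emph{after} these choices, uniformly in $\omega$.

\emph{Colours.} Let $T$ be large and let $N$ bound the number of collisions in time $2T$. By
\eqref{eq:Margin} and Lemma~\ref{lem:Window}, outside a subset of $\cA$ of $\hat\mu$-measure
$o(1)$, every flight at time $s$ has mark at most $\max(T,|s|)/10$. The transitions made during
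$[-T,T]$ then belong to a set of bounded size. For large $K'$ they therefore all have weight at
least $1/K'$, outside a further set of measure $o(1)$. The transitions of weight at least $1/K'$
located in $B(0,2T)$ form a graph with a bounded number of edges. Call its components
\emph{colours}. States of one colour are $K$-linked for a suitable $K$. Up to measure $o(1)$, a
marked trajectory has a single colour during $[-T,T]$.

We claim that, up to measure $o(1)$, this colour is a function $\chi^+$ of $(a_1,\dots,a_N)$. Draw
$(x,U)$ and $(x',U')$ independently given this word. Let $U''$ agree with $U$ at negative indices
and with $U'$ elsewhere. Each of $(x,U)$, $(x,U'')$, $(x,U')$, $(x',U')$ has law $\hat\mu|_\cA$.
Up to measure $o(1)$, the first two share a state near time $-T/2$, and the middle two share a
state near time $T/2$. So do the last two, because near time $T/2$ the word determines $J_k$ up to
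a relative error $e^{-c\sqrt T}$, and so their marks there agree. This proves the claim. In the
same way the colour is, up to measure $o(1)$, a function $\chi^-$ of the backward word. In
particular $\mu(\chi^+\ne\chi^-)=o(1)$.

\emph{Squares.} Tile $\cA$ by squares of side about $\delta$. A square is \emph{bad} if
$E^+\cup E^-$ covers more than half of it, so there are at most $C\eps_1/\delta$ bad squares. A
square is \emph{clear} if it is not bad and is at distance at least $K_0\delta$ from
$S^+\cup S^-$. Its \emph{core} is the part outside $E^+\cup E^-$.

Let $A,A'$ be the cores of equal or adjacent clear squares. All forward leaves of $A$ meet all
backward leaves of $A'$. The function $\chi^+$ is constant on forward leaves and $\chi^-$ on
backward leaves. Applying (H2) to each pair of distinct colours, we get
\[
 (\mu\otimes\mu)\{(x,x')\in A\times A':\chi^+(x)\ne\chi^-(x')\}=o(1).
\]
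So each core has one colour up to measure $o(1)$, and adjacent clear squares have the same
colour.

Call a horizontal or vertical line \emph{clean} if it stays $2K_0^2\delta$ away from the bad
squares, and a small fixed distance away from the finitely many endpoints and multiple points of
$S^+\cup S^-$. The lines that are not clean have measure $O(K_0^2\eps_1)$. Along a clean line the
colour can change only where the line crosses a single arc of $S^+\cup S^-$, say of $S^+$. Take a
clear square within $CK_0\delta$ of the crossing. The backward leaves of its core have length of
order $K_0^2\delta$, so they cross $S^+$ and run through clear squares on the other side. A
fraction of them, bounded below, pass through the same square and meet all forward leaves of its
core. By (H2) the colours on the two sides agree.

Thus the clear squares on a clean line have one colour. For small $\delta$, all but a small
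fraction of the pairs of a clean horizontal and a clean vertical line meet in a clear square. So a
single colour occupies all of $\cA$ but measure $\eps$. \qed

\subsection{Exposed points}

Consider a convex hexagon with vertices in $\omega$, sides longer than $100$, and angles within
one degree of $120^\circ$. The \emph{depth} of a point is its least signed distance to the lines
of the sides, counted positive inside. Let $e$ be the inner normal of the side that realizes it.
For depths in $[0,1/10]$ the corners of the level curves lie well inside the six vertex discs.

The hexagon is a \emph{$\theta$-barrier} if there is $h\in(0,1/20)$ such that every vacant point
within $\theta$ of the level curve of depth $h$ is within $\theta$ of at most one circle, and the
normals $n$ of that circle there satisfy $\min(|n\cdot e|,|n\wedge e|)\ge\theta$. A generic choice
of $h$ shows that every such hexagon is a $\theta$-barrier for all small $\theta$.

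\begin{lem}\label{lem:Exposed}
Let $\theta$ be small, $\beta=\theta^3$ and $0<\eps<1/2$. Suppose that a trajectory starts outside
a $\theta$-barrier and reaches depth one. Then there is a set of earlier times $t$, of measure at
least $\eps\beta/10$, and for each of them an arc of unit vectors $u$ of length $\beta$, such that
$y=X_t$ and the velocity $v$ satisfy:
\begin{itemize}
\item[(a)] $v\cdot u\ge\beta/2$;
\item[(b)] $X[0,t)$ avoids every unit disc that lies in $\{x:(x-y)\cdot u\ge0\}$ and has its
centre within $\beta^2$ of the segment $[y+u,y+2u]$;
\item[(c)] $B(y,\beta^3)$ meets at most one disc of $\omega$. If it meets one, then $y$ is within
$\eps$ of that disc, and its normals there have $n\cdot u<0$.
\end{itemize}
\end{lem}
\begin{proof}
The \emph{gain} of a flight is the amount by which it raises the record depth within
$[h,h+\beta]$. We always tilt $u$ away from $e$ by an angle in $[\beta,2\beta]$. A disc as in (b)
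then dips at most $C\beta^2$ below the depth of $y$, and does so only within $5\beta$ of $y$. The
other sides play no role, because $y$ is at distance at least $0.8$ from the corners of its level
curve.

Suppose first that some flight gains at least $\beta/4$. Take $y$ on it, between $\beta/8$ and
$\beta/4$ above the previous record, and at distance more than $\beta^3$ from all discs. The last
condition removes length $O(\beta^{3/2})$. Tilt $u$ towards the direction of motion. Then (a)--(c)
hold.

Otherwise, the flights with positive gain that end below depth $h+3\beta/4$ gain at least
$\beta/2$ in total. Let one of them gain $\Delta$ and end at $q\in\partial D(b)$, with normal $n$.
If $n\cdot e\ge\theta$, the reflected velocity has $e$-component at least $\theta$. The next flight
then leaves the strip inwards within distance $\beta/\theta<\theta$ and gains $\beta/4$, which is
excluded. So $n\cdot e\le-\theta$.

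Take $y$ on the flight within $\eps\Delta$ of $q$, and tilt $u$ towards $-n$. Then (c) holds, and
(a) follows from $v\cdot e\ge0$ and $v\cdot n<0$. By (a), the current flight avoids the half-plane
in (b) before time $t$. Let $x$ be a point of a disc in (b) whose depth does not exceed the
previous record. Then $x$ is at least $\Delta/2$ below $y$. So $x-y$ points towards the side of
$b$, within angle $2\beta$ of the level line, and $\Delta/(5\beta)\le|x-y|\le5\beta$. Hence
$(x-q)\cdot n\le-\theta|x-q|/2$ and $|x-q|<\theta$. This puts $x$ inside $D(b)$, where no earlier
flight can be, and (b) follows.
\end{proof}

\section{Proofs for Poisson environments}\label{sec:Poisson}

\subsection{Outline of the proof}\label{sec:Outline}

We shall observe the chain only at certain well connected states, called hubs. The main task is
to bound the distance travelled between hubs. A trajectory that travels far must cross many
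barriers, and at each of them it passes exposed points. At such a point we insert four discs.
Three of them hide all but a tiny facet of the fourth. Turning the facet spreads the reflected ray
over a fixed angle while leaving the environment almost unchanged. By Lemma~\ref{lem:Fan} the
reflected ray often has the future of a $\mu$-typical trajectory, however exceptional its past
was. The Mecke formula turns this into a bound on the probability of travelling far without
becoming typical.

For a translation invariant function $f$ of the environment and the marked trajectory put
\[
 \nu(f)=\Ee\int f\,1\{a_0\in[0,1)^2\}\,d\hat\mu .
\]
This measure is finite. By translation invariance of $\pre$ it is invariant under the collision
map and under time reversal.

\subsection{Good sites and good collisions}

Fix $\eta_0>0$ with $\rho(1+2\eta_0)^2<\rho_c$. The \emph{cell} of a site $z\in L_1\Z^2$ is the
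closed square of side $L_1$ centred at $z$. The site is \emph{good} if
\begin{itemize}
\item[(G1)] $B(z,100\ell)$ is $\ell$-regular for all $\ell\ge L_1$;
\item[(G2)] some $\theta$-barrier in $B(z,4L_1)$ has the whole cell at depth at least one;
\item[(G3)] between the squares of sides $2L_1$ and $3L_1$ centred at $z$ there is a circuit
around the cell that stays $2\eta_0$ away from all discs.
\end{itemize}
The circuits of neighbouring good sites intersect. Discs of radius $1+2\eta_0$ are still
subcritical, so a site is good with probability close to one if $L_1$ is large and then $\theta$ is
small. Fix $L_1$ and $\theta$ so that Lemma~\ref{lem:Circuit} holds. The base level $L$ is chosen
afterwards. \emph{Up to the end of the proof of Lemma~\ref{lem:Launch}, constants do not depend on
$L$.}

A collision is \emph{$n$-tame} if its level-$n$ window is the word of some arc with all margins at
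least $e^{-n^{1/4}}$. Let $N_L$ bound the number of level-$L$ windows at a disc $a$ for which
$B(a,10L)$ is $L$-regular. Choose $n_0\ge L$ so large that $\eps_0=e^{-n_0^{1/5}}$ satisfies
$N_L\eps_0\le e^{-n_0^{1/10}}$. For $m\ge L$ let $Y^m$ be the set of collisions such that
\begin{itemize}
\item[(Y1)] for $L\le n\le m$, the ball $B(a_0,10n)$ is $n$-regular and the collision is $n$-tame;
\item[(Y2)] if $m\ge n_0$, the collisions that have the same level-$L$ window and are $n$-tame for
$L\le n\le n_0$ have measure at least $\eps_0$.
\end{itemize}
Membership in $Y^m$ depends only on the level-$m$ window and on the centres in $B(a_0,10m)$. Put
$Y=\bigcap_mY^m$. The collisions at one disc that satisfy (Y1) but not (Y2) have measure at most
$N_L\eps_0$. Together with \eqref{eq:Margin} this gives
\begin{equation}\label{eq:Y}
 \nu(Y^c)\le Ce^{-cL^{1/10}},\qquad \nu(Y^m\setminus Y)\le Ce^{-cm^{1/10}} .
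\end{equation}

Collision $0$ is an \emph{$\ell$-launch} if the particle afterwards gets to distance $\ell$ from
$a_0$ before it hits $D(a_0)$ again or makes a collision in $Y$. Let $p(\ell)$ be the $\nu$-measure
of the $\ell$-launches. A \emph{local launch} is defined in the same way, with $\ell=m^2$ and with
$Y^m$ in place of $Y$. Every local launch is an $m^2$-launch. A site $z$ is \emph{$m$-quiet} if the
local launches from discs centred in $B(z,m^2)$ have $\mu$-measure at most $m^{-2}$.

\subsection{Inserting four discs}

\begin{lem}\label{lem:Insert}
Let $L$ be large, $m\ge L$, and let $z$ be good and $m$-quiet. Suppose that a trajectory starts
outside $B(z,5L_1)$ and reaches the cell of $z$. Then a set of quadruples of points of
$B(z,5L_1)$, of volume at least $cm^{-8}$, has the following property. When the quadruple is added
to $\omega$, the particle hits a new disc before reaching the cell. After that, and before leaving
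$B(z,4m^2)$, it runs through the whole level-$m$ window of a collision that belongs to $Y^m$ in the
new environment.
\end{lem}
\begin{proof}
\emph{The discs.} Put $s=m^{-2}$. Only boundedly many centres are near $z$. So there are constants
$\zeta>0$ and $\theta_1\le\beta^3$ such that, for any $y\in B(z,4L_1)$, every arc of unit vectors of
length $\beta$ has a subarc $[u_-,u_+]$ of length $\theta_1$ on which the distance from $y+u$ to
each centre differs from $0$ and $2$ by at least $2\zeta$. Apply Lemma~\ref{lem:Exposed} with
$\eps=\theta_1^3$. Fix one of its times $t$ and such a subarc.

Choose $b_\pm$ within $s/2$ of $y+(1+s)u_\pm$. Choose $b_0$ within $\beta^2$ of $y+\frac32u_+$, with
its distances to the centres $\zeta$ away from $0$ and $2$. These choices have volume at least
$cs^4$. For $u$ in the middle third of $[u_-,u_+]$ put
\[
 \omega'=\omega\cup\{b_-,b_+,b_0\},\qquad \omega_u=\omega'\cup\{y+u\}.
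\]
By (G1), these environments are $M$-regular at every point of $B(z,6L_1)$, for a constant $M$. By
(a) and (b), the trajectory in $\omega_u$ is unchanged until it hits $D(y+u)$ at $y$.

We need two geometric facts. First, a point of $D(y+u)$ at distance $r\ge Cs$ from $y$ lies at
depth at least $cr$ in one of the other three new discs. Indeed, if its direction from $y$ is more
than $10^\circ$ from $u$, then one of $u_\pm$ is closer to that direction by $\theta_1/3$, and the
corresponding disc works. Otherwise $D(b_+)$ works for $r\le1$ and $D(b_0)$ for $r\ge1$. Second,
near $y$ the discs $D(b_\pm)$ form a wedge of opening about $\pi-\theta_1$. So a flight in
$\omega'$ that passes within $r\ge s$ of $y$ has an end within $Cr$ of $y$, and has margin at most
$Cr$.

Let $\cF_1$ be the set of flights in $\omega'$ that come within $3$ of $y$ and have margin below
$C_1s$, where $C_1$ is a large constant. Then $\mu(\cF_1)\le Cs$. By the two facts, a flight outside
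$\cF_1$ with margin $\mar$ is a flight in every $\omega_u$, with margin at least $c\mar^2$.

\emph{The fan.} As $u$ varies, the reflected direction $v'$ sweeps an angle $2\theta_1/3$ at
constant speed. By (a), $v'\cdot u'\le-\beta/4$ for all $u'\in[u_-,u_+]$, and a reflection in the
disc of (c) only lowers these products. So within $B(y,\beta^3)$ the ray meets no new disc again.
Discard the directions within $\theta_1/10$ of the tangent to the disc of (c), if there is one. On
an interval of $u$ of length $c\theta_1$ the rays then all move away from that disc, or all hit it
at an angle at least $c\theta_1$. Hence, at distance $\beta^3/2$ from $y$, they cross a chart $\cA$
of $\omega'$ of constant radius $\eta$. There they form an increasing curve $\gamma$ of length at
least $\eta$, which $u$ traverses at bounded speed. Let $A$ and $c_1$ be given by
Lemma~\ref{lem:Fan} for $\omega'$ and $\gamma$.

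\emph{Typical futures.} Let $\tilde Y$ be the set of collisions in $\omega'$ whose level-$m$ window
satisfies the conditions of $Y^m$ in every $\omega_u$. Consider the $x\in\cA$ such that, for all
$L\le n\le m$, the flights during $[-2n,2n]$ avoid $\cF_1$ and have margins at least
$e^{-n^{1/4}/3}$. Their collision $1$ satisfies (Y1) in every $\omega_u$. Group them by the
level-$L$ window of this collision and discard the groups of measure below $\eps_0$. The remaining
ones satisfy (Y2) as well. Passages through the chart are at least $\eta$ apart in time, so by
\eqref{eq:Margin}
\begin{equation}\label{eq:Start}
 \mu(x\in\cA:\ \text{collision $1$ is not in }\tilde Y)\le Ce^{-cL^{1/10}}+Cms .
\end{equation}

If collision $1$ of $x$ is in $\tilde Y$, let $t(x)$ be the time of its first collision in
$\tilde Y$ after time $3m$. For any set $\cF$ of flights we claim that
\begin{equation}\label{eq:Flux}
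 \mu\bigl(x:\ x\text{ makes a flight in $\cF$ before time }t(x)+2m\bigr)\le Cm\,\mu(\cF).
\end{equation}
To see this, place a flight of $\cF$ at time $0$, and let $t^*$ be the time of the last collision in
$\tilde Y$ before time $-2m$. A passage through the chart that is counted in \eqref{eq:Flux} on
account of this flight occurs during $[-5m,0]$ or $[t^*-3m,t^*]$. There are at most $Cm$ such
passages, and $\mu$ is invariant.

Suppose that $x$ leaves $B(z,3m^2)$ before time $t(x)$. Its last previous collision with a disc
centred in $B(z,m^2)$ is then a local launch in $\omega$, because $\tilde Y$ agrees with the set
$Y^m$ of $\omega$ at that distance from $z$. Apply \eqref{eq:Flux} to these launches and to $\cF_1$.
By Poincar\'e recurrence, $t(x)<\infty$ for almost every $x$ that stays in the ball. Thus, outside a
set of measure $Ce^{-cL^{1/10}}+C/m\le c_1/2$, the trajectory of $x$ has $t(x)<\infty$, stays in
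$B(z,3m^2)$ until time $t(x)$, and avoids $\cF_1$ until time $t(x)+2m$. Let $A'$ be the set of these
points of $A$.

\emph{Conclusion.} Apply Lemma~\ref{lem:Fan} to $A'$ with $N$ large. For a set of $u$ of measure at
least $c$, the reflected ray in $\omega'$ follows the word of some $x\in A'$ up to time $t(x)+2m$,
with margins reduced by a factor at most $c_1$. If $C_1$ is large, it therefore does not touch
$D(y+u)$, and it is also the trajectory in $\omega_u$. It has the required property. Finally, the
map $(t,u)\mapsto X_t+u$ is injective here, since $t$ is the first hitting time of the disc, and its
Jacobian is $v\cdot u\ge\beta/2$. So the quadruples have volume at least $cs^4$.
\end{proof}

\subsection{Long excursions}

\begin{lem}\label{lem:Launch}
If $L$ is large enough, then $p(\ell)\le\ell^{-1000}$ for all $\ell\ge L^2$.
\end{lem}
\begin{proof}
Put $k=5000$. After a launch, either the next collision is not in $Y$ or the flight is longer than
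$\ell-2$. So \eqref{eq:Y} proves the claim for $L^2\le\ell\le2kL^{200}$. It remains to show, for
real $m\ge L$ and $R=m^{200}$, that the claim for $\ell=m^2$ implies the claim for $\ell=2kR$.

By Markov's inequality, a site fails to be $m$-quiet with probability at most
$Cm^6p(m^2)\le R^{-3}$. This event depends only on the centres within distance $3m^2$. The
probability that $B(0,kR)$ contains $\lceil m\rceil$ such sites at mutual distances above $6m^2$ is
at most $(C/R)^m$. Outside this event it contains at most $Cm^5$ of them.

Let $G$ be the event that, for $1\le j<k$, every path crossing $\{jR\le|x|\le(j+1)R\}$ visits the
cells of $c\sqrt R$ good $m$-quiet sites which are $\sqrt R$ away from one another and from the
boundary of this annulus. We also require in $G$ that every ball of radius $2m^3$ centred in
$B(0,kR)$ contain at most $m^9$ centres. Lemma~\ref{lem:Circuit}, applied at scale $\sqrt R$, shows
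that $\pre(G^c)$ decays faster than any power of $R$.

By the Mecke formula, $\nu$ is at most a constant times the law $\pre_0$ of the following
experiment. Add a uniform point $a_0\in[0,1)^2$ to $\omega$, and start the particle from
$\partial D(a_0)$ with the normalized measure $c_0\,dq_0\,d\varphi_0$. Events about the trajectory
are understood to include that $q_0$ is vacant. The environment under $\pre_0$ has a square
integrable density with respect to $\pre$, so $\pre_0(G^c)$ also decays faster than any power.

Say that a \emph{success} is completed when the particle finishes running through the level-$m$
window of a collision in $Y^m$. Let $A_j$ be the event that it leaves $B(0,jR)$ before completing a
success. Call a quadruple of Poisson points a \emph{trigger} if it lies in $B(z,5L_1)$ for a site
$z$ with $|z|\ge jR+m^3$, the ball $B(z,2m^3)$ contains at most $m^9+4$ centres, and
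\begin{itemize}
\item[(i)] with the quadruple removed, no success is completed before the time $t$ at which the
particle first meets one of its four discs;
\item[(ii)] with the quadruple present, a whole success takes place after time $t$ and before the
particle next leaves $B(z,4m^2)$.
\end{itemize}
A success depends only on the centres within distance $10m$. So the existence of a trigger implies
$A_j$. Moreover, two triggers cannot have sites more than $m^3$ apart. The success of the earlier
one would be completed before the later one is met, and would survive its removal, contradicting
(i). So there are at most $Cm^{36}$ triggers.

On $A_{j+1}\cap G$, Lemma~\ref{lem:Insert} provides quadruples of volume $c\sqrt R\,m^{-8}$ that
become triggers when added. The Mecke formula for the expected number of triggers gives
\[
 c\sqrt R\,m^{-8}\,\pre_0(A_{j+1}\cap G)\le Cm^{36}\,\pre_0(A_j).
\]
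Hence $\pre_0(A_{j+1})\le R^{-1/4}\pre_0(A_j)+\pre_0(G^c)$, and $\pre_0(A_k)\le R^{-1200}$.

A $2kR$-launch outside $A_k$ makes a collision in $Y^m\setminus Y$ within $B(0,kR)$ before it
returns to its disc. Each such collision is reached by at most one launch from each disc. By the
Cauchy--Schwarz inequality, these launches have $\nu$-measure at most
$CR^2\nu(Y^m\setminus Y)^{1/2}$. With \eqref{eq:Y} this gives $p(2kR)\le(2kR)^{-1000}$ when $L$ is
large.
\end{proof}

Now fix $L$. A \emph{hub} is the level-$L$ window of a collision in $Y$. The set of hubs is
invariant under reversal. A \emph{bridge} is the part of a marked trajectory between two
consecutive times at which $Z_k$ is a hub.

\begin{lem}\label{lem:Hubs}
There is $K$ such that every hub $w$ is $K$-linked to $\bar w$. Moreover, the collisions that start
a bridge of diameter at least $R$ have $\nu$-measure at most $CR^{-100}$.
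\end{lem}
\begin{proof}
Let collision $0$ be in $Y$. Let $j_k$ be the integer part of the least string length between
$a_0$ and the nearer end of flight $k$. If $\lambda_k\le L+j_k$ for all $k$, then $Z_0$ is the
level-$L$ window of collision $0$, by superadditivity. For $n=L+j_k$, the level-$n$ window of
flight $k$ lies in the level-$4n$ window of collision $0$, and this collision is $4n$-tame. By
Lemmas~\ref{lem:Basic} and~\ref{lem:Window}, given the trajectory,
\begin{equation}\label{eq:Marks}
 P(\lambda_k>L+j_k\text{ for some $k$ with }j_k\ge j)
 \le\sum_{n\ge L+j}e^{Cn^{1/10}-\sqrt n}.
\end{equation}
For $j=0$ this is below $1/2$. By (Y2) and \eqref{eq:Margin}, the collisions of $Y$ whose window is a
given hub $w$ have measure at least $\eps_0/2$. So $\kappa(w)\ge\eps_0/4$.

By tameness and Lemma~\ref{lem:Window}, all trajectories with $Z_0=w$ lie in one chart of radius
$ce^{-2L^{1/4}}$, centred at the midpoint of flight $0$ of an arc that witnesses $L$-tameness. Their
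reversals lie in the same chart and have $Z_1=\bar w$. Theorem~\ref{thm:Link} with $\eps=\eps_0/8$
proves the first claim.

The bridges that contain an $R^{1/4}$-launch within distance $R$ of their start have $\nu$-measure
at most $CR^2p(R^{1/4})$, since distinct bridges are disjoint. Any other bridge of diameter at least
$R$ contains $c\sqrt R$ collisions of $Y$ at mutual distances at least $\sqrt R$. These can be
selected from the unmarked trajectory. For each of them, the flights with $j_k<R^{1/4}$ obey their
bounds with probability at least $1/2$, and these events are independent. The other flights are
controlled by \eqref{eq:Marks}. So the probability that none of the selected states is a hub is at
most $Ce^{-cR^{1/8}}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:IP}}

From now on we consider only trajectories in $V_\omega^\infty$.

\emph{Ergodicity.} Join two states if $\kappa(w,w')+\kappa(w',w)>0$. Let $\eps\to0$ in
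Theorem~\ref{thm:Link}. Then almost all trajectories in a chart have their states in one component
of this graph. Any two charts in $V_\omega^\infty$ are joined by a chain of overlapping charts, so
the graph is connected. The state and the environment, seen from $a_k$, form a stationary Markov
chain under $\nu$. An invariant event of this chain is a function of the present value that is
constant along edges. It is therefore a translation invariant function of $\omega$, and so it is
trivial. Thus $\nu$ is ergodic.

Hubs have positive $\nu$-measure by \eqref{eq:Y} and \eqref{eq:Marks}. The successive hubs
$H_0,H_1,\dots$ form a Markov chain which, with the environment seen from it, is stationary and
ergodic. Write $E$ and $\|\cdot\|$ for its normalized expectation and $L^2$ norm. Up to translation,
$(H_0,H_1)$ has the same law as $(\bar H_1,\bar H_0)$.

Call a function of the environment and the hub \emph{stationary} if it is bounded and translation
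invariant. We consider functions $h=\mathbf e\cdot a+f$, where $a$ is the location of the hub,
$\mathbf e\in\R^2$, and $f$ is stationary. Put $\nabla h=h(H_1)-h(H_0)$. It is in $L^2$ by
Lemma~\ref{lem:Hubs}. Extend $h$ to all states as its expected value at the next hub. The increments
of the extension along a bridge are orthogonal, so
\begin{equation}\label{eq:Energy}
 \Ee\sum_{w\text{ located in }[0,1)^2}\ \sum_{w'}\kappa(w,w')\,|h(w')-h(w)|^2=C\|\nabla h\|^2 .
\end{equation}

\emph{Sector condition.} Split $h$ into its even and odd parts $h_{\rm ev}$ and $h_{\rm odd}$ under
$w\mapsto\bar w$. Each hub is $K$-linked to its reversal, and the hubs located in a unit square have
bounded total weight. So \eqref{eq:Energy} gives $\|h_{\rm odd}\|\le C\|\nabla h\|$. Time reversal
gives $\|\nabla h_{\rm ev}\|\le\|\nabla h\|$. For stationary $f$, reversal and stationarity give,
respectively,
\begin{align*}
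 E[f_{\rm ev}(H_0)\nabla h_{\rm ev}]&=-\tfrac12E[\nabla f_{\rm ev}\nabla h_{\rm ev}],\\
 E[f_{\rm ev}(H_0)\nabla h_{\rm odd}]&=-E[h_{\rm odd}(H_1)\nabla f_{\rm ev}].
\end{align*}
The remaining term $E[f_{\rm odd}(H_0)\nabla h]$ is bounded directly. We conclude that
\begin{equation}\label{eq:Sector}
 |E[f(H_0)\nabla h]|\le C\|\nabla f\|\,\|\nabla h\|,\qquad
 -E[f(H_0)\nabla f]=\tfrac12\|\nabla f\|^2 .
\end{equation}

\emph{Martingale approximation.} Let $\mathcal H$ be the $L^2$ closure of the gradients of
stationary functions. By \eqref{eq:Sector} and the Lax--Milgram theorem there is
$\psi\in\mathcal H$ such that $\nabla(\mathbf e\cdot a)-\psi$ has conditional mean zero given $H_0$
and $\omega$.

Write $\psi=\nabla f+\psi'$ with $\|\psi'\|\le\eps$, and let $b=E[\psi'\mid H_0,\omega]$. By
\eqref{eq:Sector}, $|E[bf']|\le C\eps\|\nabla f'\|$ for every stationary $f'$. We use the following
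inequality \cite[Lemma~2.4]{KLO}. If a stationary Markov process $\Xi$ has generator $\mathcal G$,
and $\langle b,f'\rangle^2\le\Lambda\langle f',-\mathcal Gf'\rangle$ for all $f'$, then
\[
 E\sup_{s\le t}\Bigl(\int_0^sb(\Xi_r)\,dr\Bigr)^2\le24\Lambda t .
\]
Apply it to our chain run with exponential holding times, and apply Doob's inequality to the
martingale $\sum\psi'-\int b$. Since $f$ is bounded and $\eps$ is arbitrary, the maximum of the
first $n$ partial sums of $\psi$, in absolute value, is $o(\sqrt n)$ in probability.

The invariance principle for martingales with stationary ergodic square integrable increments holds
conditionally on almost every $(H_0,\omega)$. So the locations of the hubs converge to a Brownian
motion with a nonrandom covariance, in probability with respect to $(H_0,\omega)$. Its variance in
the unit direction $\mathbf e$ is $\|\nabla(\mathbf e\cdot a)-\psi\|^2\ge\inf_f\|\nabla h\|^2$.

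\emph{Nondegeneracy.} At each good site choose a chart of radius $\eta_0$ centred on the circuit of
(G3). The argument for \eqref{eq:Start}, without inserted discs, shows that most of its collisions
are in $Y$. By \eqref{eq:Marks}, hubs carry at least a third of its measure. So the set of states in
Theorem~\ref{thm:Link}, taken with a small $\eps$, contains a hub. Choose one, in a translation
covariant way. The charts of neighbouring good sites are joined along the circuits by a bounded
number of charts, with overlaps bounded below. So the hubs chosen at neighbouring good sites are
$K$-linked for a constant $K$.

Let $\Gamma(z)$ be the value of $h$ at the hub chosen at the site of the infinite good cluster
nearest to $z$. Then $\Gamma(z)-\mathbf e\cdot z$ is stationary and integrable. For a neighbour $z$
of $0$ we therefore have $\Ee[\Gamma(z)-\Gamma(0)]=\mathbf e\cdot z$. By Lemma~\ref{lem:Circuit},
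the two sites involved are joined by good sites within a radius that has moments of all orders. The
Cauchy--Schwarz inequality and \eqref{eq:Energy} give $\Ee|\Gamma(z)-\Gamma(0)|\le C\|\nabla h\|$.
Hence $\inf_f\|\nabla h\|>0$.

\emph{Return to the flow.} The mean duration of a bridge is finite by Kac's formula, because
$\nu(\tau_0)<\infty$. By the ergodic theorem, the time of the $n$th hub is asymptotic to a positive
constant times $n$. By Lemma~\ref{lem:Hubs}, the largest diameter of the first $n$ bridges is
$o(\sqrt n)$. So the invariance principle holds for the flow started at a hub.

Finally, we may assume $g\ge0$. By ergodicity almost every marked trajectory reaches a hub, and its
law at that moment is absolutely continuous with respect to $\pre\otimes\hat\mu$. Approximate the
density in $L^1$ by bounded functions of $\omega$ and finitely many states, supported on hubs in a
bounded region. Then apply the Markov property at a later hub. The initial part of the path
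disappears under scaling, so the asserted convergence follows. The covariance is a multiple of the
identity because $\pre$ is invariant under rotations. \qed

\subsection{Proof of Theorem~\ref{thm:Rec}}

Schmidt \cite{Sch} and Conze \cite{Con} proved that the partial sums $S_n$ of a stationary ergodic
sequence in $\R^2$ satisfy $\liminf|S_n|=0$ almost surely if $S_n/\sqrt n$ has a Gaussian limit law.
By the previous proof this applies to $a_n-a_0$ under $\nu$. Since $\omega$ is locally finite,
almost every trajectory returns to its initial disc infinitely often. The collisions with one disc
have finite measure, so the shift is conservative under $\hat\mu$. Every state of the chain $(Z_k)$
is therefore recurrent. The graph of the chain is connected, so the chain is irreducible. The shift
of an irreducible recurrent chain is conservative and ergodic, and the collision map is a factor of
it. \qed

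\section{Conclusions}\label{sec:Concl}

For the planar Poisson Lorentz gas, trapping is the only obstruction to normal diffusion. The
particle has a Brownian scaling limit exactly when it starts, generically, in an unbounded vacant
component.

We have not proved that the convergence holds for almost every environment, only that it holds in
probability. The proof gives no useful bound on $\sigma$, and so says nothing about its behaviour
near $\rho_c$. Higher dimensions also remain open, since Lemmas~\ref{lem:Fan} and~\ref{lem:Exposed}
both rely on planar geometry.

\appendix
\section{Circuits of good sites}

The following renormalization is of the kind used by Gou\'er\'e \cite{Gou}.

\begin{lem}\label{lem:Circuit}
Let $L_1$ be large and then $\theta$ small. The good sites almost surely have a unique infinite
nearest-neighbour cluster. With probability at least $1-Ce^{-R^c}$, the annulus
$B(z,2R)\setminus B(z,R)$ contains a circuit of this cluster around $z$.
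\end{lem}
\begin{proof}
Let $q(n)$ be the probability that sites which are not good form a path, diagonal steps allowed,
from $B(0,nL_1)$ to the complement of $B(0,2nL_1)$. Such a path at scale $100n$ contains translates
of two paths at scale $n$. Their centres are at least $50nL_1$ apart and can be chosen from a
bounded number of positions. Except with probability $\eps_n=Cn^2e^{-c(nL_1)^{1/10}}$, no site
involved violates (G1) with $\ell\ge nL_1/10$. Outside this event, the two paths are produced by
conditions on disjoint regions of the plane. Hence
\[
 q(100n)\le Cq(n)^2+\eps_n .
\]
Both $q(1)$ and $\sup_n\eps_n$ can be made as small as we like, so induction gives
$q(100^j)\le\exp(-1.2^j)$. By planar duality, annuli of size $R$ contain good circuits and good
radial crossings except with probability $Ce^{-R^c}$. Those at the scales $R,2R,4R,\dots$ join into
an infinite cluster, which meets every other infinite cluster.
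\end{proof}

\end{document}
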